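\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,enumitem,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RPP}{\mathbb{R}\mathcal{P}^2}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\inn}{in}

\title{Lines, convex polygons, and double chains:\\ an off-diagonal projective Erd\H{o}s--Szekeres theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an affine chart, a convex polygon of the real projective plane appears either as an ordinary convex polygon or as a double chain. Balko, Scheucher, and Valtr showed that the number of points in general position needed to force one of these two configurations on $k$ points lies between $2^{k-O(\log k)}$ and $2^{k+O(\sqrt{k\log k})}$.

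We let the two configurations have different sizes and we drop general position. Let $k\ge\ell$ and $s=k-\ell+2$. For sets with at most $t$ points on a line, the number of points needed to force a convex $k$-gon or a double chain of size $\ell$ is $ts2^\ell/\sqrt\ell$, up to a factor of $2^{O(\log^2\min\{s,\ell\})}$. Thus the exponential growth is governed by the double chain alone, and the dependence on $k$ and on $t$ is linear. For $k=\ell$ we obtain the exact order of magnitude $t2^k/\sqrt k$.

The main tool is a stability theorem: a set whose size is within a constant factor of the extremal one contains two mutually avoiding subsets of linear size.
\end{abstract}

\section{Introduction}

\subsection{Convex polygons in the Euclidean plane}

All point sets in this paper are finite and all logarithms are binary. A subset of $\R^2$ is in \emph{general position} if no three of its points are collinear, and in \emph{convex position} if each of its points is a vertex of its convex hull. Let $ES(k)$ be the least $N$ such that any $N$ points in general position include $k$ points in convex position.

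Erd\H{o}s and Szekeres~\cite{ES35,ES60} proved $2^{k-2}+1\le ES(k)\le\binom{2k-4}{k-2}+1$. Suk~\cite{Suk} showed that $ES(k)=2^{k+o(k)}$. The error term in the exponent was lowered to $O(\sqrt{k\log k})$ by Holmsen, Mojarrad, Pach, and Tardos~\cite{HMPT}, to $O(k^{1/3})$ by Hu, Shao, and Shen~\cite{HSS}, and to $O(\log k)$ in the recent preprint~\cite{Poly}. Our proofs use none of these upper bounds.

Conlon, Fox, He, Mubayi, Suk, and Verstraete~\cite{CFHMSV} studied sets with at most $t$ points on a line. They placed the corresponding threshold between $\Omega(t2^k)$ and $t^2\,2^{k+O(\sqrt{k\log k})}$.

\subsection{Convex polygons in the real projective plane}

Deleting a line from the real projective plane $\RPP$ leaves an affine plane. A \emph{projective $k$-gon} is a convex polygon with exactly $k$ vertices in one of these affine planes. A point set \emph{contains} the polygon if it contains its vertices.

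Consider a projective polygon with vertices in $\R^2\subset\RPP$. If it misses the line at infinity, then it is an ordinary convex polygon. Otherwise its vertex set is called a \emph{double chain}. A double chain consists of two nonempty convex chains, its \emph{branches}, and the line of any side of the polygon strictly separates the remaining points of one branch from the remaining points of the other; see~\cite[Observation~1]{BSV}.

Harborth and M\"oller~\cite{HM} introduced the least number $ES^p(k)$ of points in general position that forces a projective $k$-gon. Balko, Scheucher, and Valtr~\cite[Theorem~1]{BSV} proved
\begin{equation}\label{eq:BSV}
2^{k-O(\log k)}\le ES^p(k)\le 2^{k+O(\sqrt{k\log k})}.
\end{equation}
Their upper bound comes from $ES^p(k)\le ES(k)$, so~\cite{Poly} improves it to $2^{k+O(\log k)}$. Double chains play no role in these upper bounds. To measure their contribution, we give them a parameter of their own.

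\begin{definition}[The off-diagonal numbers]
For integers $t\ge2$ and $k,\ell\ge3$, let $ES_t(k,\ell)$ be the least $N$ such that every set of at least $N$ points in $\R^2$, with at most $t$ on any line, contains $k$ points in convex position or a double chain of size $\ell$.
\end{definition}

The line at infinity can be chosen to miss a given finite set. Hence $ES^p_t(k):=ES_t(k,k)$ is the threshold for projective $k$-gons in subsets of $\RPP$ with at most $t$ collinear points, and $ES^p_2(k)=ES^p(k)$.

\section{Our results}

For $k>\ell$, the results above give only $ES_2(k,\ell)\le ES(k)$, which is exponential in $k$. Our main theorem shows that the true dependence on $k$ is linear.

\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that, for all integers $t\ge2$ and $k\ge\ell\ge20$, and for $s=k-\ell+2$,
\[
c\,ts\,\frac{2^\ell}{\sqrt\ell}\ \le\ ES_t(k,\ell)\ \le\ 2^{C\log^2\min\{s,\ell\}}\cdot ts\,\frac{2^\ell}{\sqrt\ell}.
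\]
\end{theorem}

In particular, $ES_t(k,\ell)=tk\,2^{\ell+O(\log^2\ell)}$ throughout the range $k\ge\ell$. For instance, if the largest subset in convex position of an $N$-point set in general position has $k$ points, then the set contains a double chain of size $\log(N/k)-O((\log\log N)^2)$.

The two bounds agree up to a constant factor whenever $k-\ell$ is bounded. This gives a sharp form of~\eqref{eq:BSV} that does not need general position.

\begin{corollary}\label{cor:diag}
Uniformly in $t\ge2$ and $k\ge20$, we have $ES^p_t(k)=\Theta\big(t\,2^k/\sqrt k\big)$.
\end{corollary}

The upper bounds rest on a structural result. We say that $X$ \emph{avoids} $Y$ if $\conv X\cap\conv Y=\emptyset$ and no line through two points of $X$ meets $\conv Y$. Two sets are \emph{mutually avoiding} if each avoids the other. Aronov et al.~\cite{Aronov} found mutually avoiding subsets of size $\Omega(\sqrt N)$ among any $N$ points in general position, and Valtr~\cite{Valtr} showed that this order is best possible. In nearly extremal sets for our problem, one can find such subsets of linear size.

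\begin{theorem}\label{thm:stab}
There is a constant $C_0$ with the following property. Let $K,t,d\ge2$ be integers. Let $P\subset\R^2$ have at most $t$ points on any line and contain no projective polygon with more than $K$ vertices. If
\[
|P|\ge t\cdot\max\big\{2^{K-d}/\sqrt K,\ d^{C_0}\big\},
\]
then $P$ has two mutually avoiding subsets, each with at least $|P|/d^{C_0}$ points.
\end{theorem}

It is essential that the loss $d^{C_0}$ does not depend on $K$. We derive Theorem~\ref{thm:main} from Theorem~\ref{thm:stab} in Section~\ref{sec:main} and prove Theorem~\ref{thm:stab} in Section~\ref{sec:stab}.

\section{Discussion}

When $k-\ell$ is unbounded, Theorem~\ref{thm:main} falls short of the exact order of magnitude. Our proof halves $s$ about $\log s$ times and loses a power of $s$ each time. We expect the lower bound to be the truth, but we could not prove this.

\begin{conjecture}
For $k\ge\ell\ge20$, we have $ES_t(k,\ell)=\Theta\big(t(k-\ell+1)2^\ell/\sqrt\ell\big)$.
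\end{conjecture}

For $\ell>k$, the inequalities $ES^p_t(k)\le ES_t(k,\ell)\le ES^p_t(\ell)$ determine the order of magnitude as long as $\ell-k$ is bounded. The whole range $\ell>k$ contains the classical problem, since $ES_2(k,2k)=ES(k)$.

Our constants are very large, and we have not tried to optimize them.

\begin{problem}
Does $ES^p(k)\sqrt k/2^k$ converge, and if so, to what limit?
\end{problem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We write $\beta(n)=2^n/\sqrt n$. This function is increasing for real $n\ge1$, and $\binom nj\le\beta(n)$ for all integers $n\ge1$ and $j$.

\subsection{The lower bound}

Put $a=\lfloor\ell/2\rfloor-8$ and $m=\lceil s/2\rceil$. A \emph{cup} (\emph{cap}) is a set of points on the graph of a strictly convex (concave) function. Erd\H{o}s and Szekeres~\cite{ES35} constructed a set $E$ of $\binom{2a}{a}$ points in general position, with distinct $x$-coordinates, in which all cups and caps have at most $a+1$ points. By~\cite[Section~4]{BSV}, where this set is called $S_{a+2,a+2}$, every projective polygon in $E$ has at most $2a+3$ vertices.

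For $i=1,\dots,m$, let the \emph{cluster} $E_i$ be the image of $E$ under $(x,y)\mapsto(i+\varepsilon^2y,\,i^2+\varepsilon x)$. For small $\varepsilon>0$, the union $P_0$ of the clusters is in general position and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item A line through two points of $E_i$ is steeper than all lines joining two clusters, and it has the clusters of smaller index on its left and those of larger index on its right.
\item Points chosen from distinct clusters are in convex position.
\item The angular order of $E_i$ around a point of another cluster is its order by height.
\end{enumerate}
Call a side of a polygon or of a branch \emph{short} if its ends lie in one cluster, and \emph{long} otherwise.

A convex polygon that meets $m'$ clusters has at most $m'-1$ long sides on each of its upper and lower hulls. By (a), its upward short sides are consecutive. They therefore come from a single cup or cap of $E$, and there are at most $a$ of them. The same is true of the downward ones. So convex polygons in $P_0$ have at most $2a+2m-2$ vertices.

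Now consider a double chain with branches $A$ and $B$. If $z\in B$ and $p,q,r$ occur in this order on $A$, then $q$ lies inside the triangle $prz$. By (b), the branch $A$ meets at most three clusters, so it has at most four long sides. If $A$ had short sides in $E_i$ and in $E_j$ with $i<j$, then (a) would confine $B$ both to $E_1\cup\dots\cup E_i$ and to $E_j\cup\dots\cup E_m$. Hence the short sides of $A$, if there are any, lie in one cluster $E_i$. If $B\not\subseteq E_i$, then by (c) the set $A\cap E_i$ comes from a cup or a cap, and $A$ has at most $a$ short sides. If $B\subseteq E_i$, then the short sides of both branches lie in $E_i$, and there are at most $2a+3$ of them altogether. The same reasoning applies to $B$. Thus $|A|+|B|\le2+8+(2a+3)=2a+13$.

Finally, replace each point of $P_0$ by $t$ points on a short segment through it. Take the segments parallel, in a direction not determined by $P_0$, and so short that no line meets three of them. The new set has at most $t$ points on a line. Suppose that a projective polygon with at least five vertices uses two points $p,p'$ of one segment. No line through two other vertices separates $p$ from $p'$. So they do not lie on different branches, and they are consecutive. The lines of three sides are never concurrent, so at most two segments are used twice. Deleting at most two vertices therefore leaves a set with the order type of a subset of $P_0$.

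Consequently, convex polygons have at most $2a+2m<k$ vertices and double chains have at most $2a+15<\ell$ points. The set has $tm\binom{2a}{a}=\Omega(ts\beta(\ell))$ points, as required.

\subsection{Chains and walls}

From now on, every point set has at most $t$ points on any line. An \emph{edge} of a set $X$ is a triple $(p,q,\theta)$ with $p,q\in X$ and $\theta\in\R$ such that $q-p$ is a positive multiple of $(\cos\theta,\sin\theta)$. A \emph{chain} of length $n\ge0$ consists of points $p_0,\dots,p_n$ and edges $(p_{i-1},p_i,\theta_i)$ with $\theta_1<\dots<\theta_n$.

Let $X$ and $Y$ be nonempty sets with disjoint convex hulls. Consider the pairs $(x,\theta)\in\conv X\times\R$ for which the line through $x$ with direction $\theta$ meets $\conv Y$. We call the connected components of this set the \emph{walls of $Y$ over $X$}. Over a point $x$, a wall $W$ is a closed interval $W(x)$ of length less than $\pi$ that depends continuously on $x$. The other walls are the translates $W+j\pi$ with $j\in\mathbb Z$. If no line meets all of $\conv X$, $\conv Y$, and $\conv Y'$, then the walls of $Y$ and those of $Y'$ are disjoint and alternate.

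An edge $(p,q,\theta)$ lies \emph{before}, \emph{in}, or \emph{after} $W$ according to the position of $\theta$ relative to $W(p)$. Using $W(q)$ gives the same answer, because sliding from $p$ to $q$ does not change the line. A chain lies \emph{between} walls $V<W$ if all its edges lie after $V$ and before $W$. For $Z\subseteq X$, let $c_Z(V,W)$ be the maximum length of such a chain in $Z$.

The chains between two consecutive walls of $Y$ are exactly the paths that turn strictly left at each inner vertex and have $Y$ strictly on the same side of every edge. Such a chain is \emph{outer} if $Y$ is on the left, and \emph{inner} if $Y$ is on the right. Let $\out(X,Y)$ and $\inn(X,Y)$ be the maximum lengths of these two kinds of chains in $X$. For any wall $V$ of $Y$, put
\[
S(X,Y)=\out(X,Y)+\inn(X,Y)=c_X(V,V+\pi)+c_X(V+\pi,V+2\pi).
\]

Joining chains from different regions is central to~\cite{Suk,HMPT}. In the projective plane, both kinds of chains can be joined.

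\begin{lemma}\label{lem:join}
Let $X$ and $Y$ have disjoint convex hulls, and let $K,L\ge2$. If $X\cup Y$ has at most $K$ points in convex position and no double chain with more than $L$ points, then
\[
\out(X,Y)+\out(Y,X)\le K-2\qquad\text{and}\qquad\inn(X,Y)+\inn(Y,X)\le L-2.
\]
\end{lemma}

\begin{proof}
An outer or inner chain in $X$ is strictly monotone in the angular order around a point $z\in Y$. Send to infinity a line through $z$ that misses $\conv X$, with $z$ as the vertical direction. The chain becomes a cup or a cap. Hence each of its edges has all other vertices of the chain strictly on its left.

In the union of an outer chain of $X$ and an outer chain of $Y$, each edge thus has all other points strictly on one side. So the union is in convex position. This also holds when a chain is a single point, since the two chains are separated by a line. For two inner chains, the same argument applies after a line strictly separating $X$ from $Y$ is sent to infinity. The resulting polygon meets the original line at infinity, so its vertices form a double chain.
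\end{proof}

Next, we encode points by lattice paths. In general position this is a known way to prove the cups--caps theorem; see~\cite{MS,NY,BB,HSS}. A related encoding for sets with collinear points is used in~\cite{CFHMSV}.

Fix a set $Z$ and a wall $V$ over it. The \emph{state} of $p\in Z$ at $\theta\in\R$, with respect to $(Z,V)$, is $\sigma_p(\theta)=(u_p(\theta),v_p(\theta))$, where
\begin{itemize}
\item $u_p(\theta)$ is the maximum length of a chain in $Z$ between $V$ and $V+\pi$ that ends at $p$ and has all angles less than $\theta$, and
\item $v_p(\theta)$ is the maximum length of a chain in $Z$ between $V+\pi$ and $V+2\pi$ that ends at $p$ and has all angles less than $\theta+\pi$.
\end{itemize}
Both coordinates are nondecreasing step functions, bounded by those of the \emph{corner}
\[
\big(c_Z(V,V+\pi),\ c_Z(V+\pi,V+2\pi)\big).
\]
Replacing $V$ by $V+\pi$ only shifts $\theta$ and swaps the coordinates. Let $(p,q,\theta)$ be an edge between $V$ and $V+\pi$. Appending this edge, or its reverse $(q,p,\theta+\pi)$, to an optimal chain gives
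\begin{equation}\label{eq:state}
u_q(\theta^+)>u_p(\theta)\qquad\text{and}\qquad v_p(\theta^+)>v_q(\theta),
\end{equation}
where $\theta^+$ denotes the limit from the right. A monotone lattice path from $(0,0)$ to the corner \emph{fits} $p$ if it passes through all values of $\sigma_p$.

\begin{lemma}\label{lem:count}
Let $Z$ avoid $Y$, and take states with respect to $Z$ and a wall $V$ of $Y$. Let $Z'\subseteq Z$, and let $\Omega$ be the set of paths that fit some point of $Z'$. Then $|Z'|\le2t|\Omega|$. In particular, $|Z|\le2t\beta(n)$ for every $n\ge\max\{1,S(Z,Y)\}$.
\end{lemma}

\begin{proof}
Call $\theta$ \emph{double} for $p$ if both $u_p$ and $v_p$ jump at $\theta$, and let $j_p$ be the number of such angles. At least $2^{j_p}$ paths fit $p$. So it is enough to show that, for each path, the sum of $2^{-j_p}$ over the points $p$ that it fits is at most $2t$.

Since $Z$ avoids $Y$, any two of these points can be named $p,q$ so that some edge $(p,q,\theta)$ lies between $V$ and $V+\pi$. If $\theta$ were double for neither point, then the path would contain both $(u_p(\theta),v_p(\theta^+))$ and $(u_q(\theta^+),v_q(\theta))$. This is impossible, as these lattice points are incomparable by~\eqref{eq:state}. Thus each pair lies on a line whose direction is double for one of its two points.

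If the path fits $n_j$ points with $j_p\le j$, it follows that $\binom{n_j}2\le n_j\,j(t-1)$, that is, $n_j\le2j(t-1)+1$. The sum in question equals $\sum_{j\ge0}n_j2^{-j-1}\le2t-1$.
\end{proof}

\subsection{The upper bound}

Here we assume Theorem~\ref{thm:stab}. Halving an excess at the price of passing to a subset is also the scheme of Hu, Shao, and Shen~\cite{HSS}, whose reduction step is different.

Put $L=\ell-1$. For an integer $r\ge0$, let $f(r)$ be the supremum of $|P|/(t\beta(L))$ over all sets $P$ with at most $L+r$ points in convex position and no double chain of size $\ell$. Consider such a set, and put $K=L+r$ and $d=r+2$. If $|P|\ge td^{C_0}\beta(L)$, then Theorem~\ref{thm:stab} gives mutually avoiding subsets $A,B$ with at least $|P|/d^{C_0}$ points each. By Lemma~\ref{lem:join}, we have $S(A,B)+S(B,A)\le2L+r$, so we may assume
\[
S(A,B)\le L+\lfloor r/2\rfloor.
\]
For $r=0$, Lemma~\ref{lem:count} gives $|A|\le2t\beta(L)$, and hence $f(0)\le2^{C_0+1}$.

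Let $r\ge1$. Since $A$ avoids $B$, the boundary of any convex polygon in $A$ splits into an inner chain, formed by the sides visible from $B$, and an outer chain. So the polygon has at most $S(A,B)$ vertices. This shows $f(r)\le(r+2)^{C_0}\max\{1,f(\lfloor r/2\rfloor)\}$, and therefore
\begin{equation}\label{eq:f}
f(r)\le2^{O(\log^2(r+2))}.
\end{equation}
Taking $r=k-\ell$ proves the upper bound for $s\le\ell$.

Now let $s>\ell$, so that $k\le2s$. Let $P$ contain no convex $k$-gon and no double chain of size $\ell$. After a rotation, its points have distinct $x$-coordinates. Cut $P$ by vertical lines into groups of $N_0=\lfloor t\beta(L)f(5L)\rfloor+1$ points, with fewer than $N_0$ points left over. Each group has more than $6L$ points in convex position, so it contains a cup or a cap with $3L$ edges. Choose one in each group and keep only its middle $L$ edges.

Consider a kept edge of a cup, and a point $z$ to the right of its group. If $z$ were on or below the line of this edge, then it would be strictly below the lines of the last $L$ edges of the cup. These edges would form an inner chain for $\{z\}$, contrary to Lemma~\ref{lem:join}. The same argument works for points to the left of the group, and for caps. So every kept edge has all other endpoints of kept edges strictly on one side, and these endpoints are in convex position. We get $L\lfloor|P|/N_0\rfloor<k$, and thus $|P|<(k/L+1)N_0$. Together with~\eqref{eq:f}, this finishes the proof of Theorem~\ref{thm:main}.

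\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

The idea is the following. In a nearly extremal set, Lemmas~\ref{lem:join} and~\ref{lem:count} are nearly tight for most pairs of small parts. Every other part, used as a viewpoint, then forces the lattice paths of a given part to pass close to a prescribed point. Few paths can do so at many well-separated places. Hence the edges of the part point in few directions, and most viewpoints are avoided. This argument needs avoiding sets as its input, but their relative size enters only through its logarithm. We can therefore run a downward induction.

Fix $P$, $K$, and $t$ as in the theorem. All sets considered below are subsets of $P$. We call $Z$ \emph{$d$-large} if $|Z|\ge t2^{-d}\beta(K)$. Lemma~\ref{lem:join} gives
\begin{equation}\label{eq:sum}
S(X,Y)+S(Y,X)\le2K
\end{equation}
for sets with disjoint convex hulls. Lemma~\ref{lem:count} shows that, for $d+2\le K/2$,
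\begin{equation}\label{eq:long}
S(Z,Y)\ge K-d-2\qquad\text{whenever $Z$ is $d$-large and avoids $Y$.}
\end{equation}
We also use the following fact, which is proved by applying its hypothesis to the set of exceptional points.

\begin{observation}\label{obs}
Suppose that every subset of $Z$ with at least $\varepsilon|Z|$ points contains a chain of length at least $n$ between $V$ and $W$. Then all but fewer than $\varepsilon|Z|$ points of $Z$ begin such a chain in $Z$, and all but fewer than $\varepsilon|Z|$ points end one.
\end{observation}

\subsection{Reduction to random pairs of parts}

For $m=4^j$, an \emph{$m$-system} is a family of $m$ nonempty sets of equal size whose convex hulls are pairwise disjoint, and such that every line meets at most $3^j$ of the hulls. Part~(i) of the next lemma is Willard's partition~\cite{Willard}. Partitions with few crossings were used to find almost avoiding pairs by Pach, Rubin, and Tardos~\cite{PRT}.

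\begin{lemma}\label{lem:system}
Let $m$ be a power of $4$.
\begin{enumerate}[label=(\roman*)]
\item Every set $Q$ with $|Q|\ge6tm$ contains an $m$-system whose members have at least $|Q|/m-3t$ points.
\item For three independent uniformly random members of an $m$-system, the probability that some line meets all three convex hulls is at most $9m^{-1/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the ham-sandwich theorem, there are two lines such that each of the four open regions they define contains at most $|Q|/4$ points, and hence at least $|Q|/4-2t$ points. A line meets at most three of these regions. Repeat this $j$ times, trimming all parts to a common size.

(ii) For two disjoint compact convex sets, the directions of the lines that meet both form a proper closed arc. For each end of the arc there is just one such line, which we call \emph{extreme}. By Helly's theorem for intervals, three sets have a common transversal in a given direction as soon as each two of them do. So if three distinct hulls have a common transversal, then an extreme line of two of them meets the third. The probability is thus at most $3/m+6\cdot3^j/m\le9m^{-1/5}$.
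\end{proof}

Let $\delta_\omega(X,Y)$ be the least fraction of the points of $X$ whose removal leaves a union of at most $\omega$ sets, each of which avoids $Y$.

\begin{proposition}\label{prop}
There is an absolute constant $\tau_0$ such that the following holds for every power of two $\tau\ge\tau_0$. Let $m=\tau^{200}$ and $\omega=\tau^{5000}$, and let $\F$ be an $m$-system of $\tau$-large sets. Then independent uniformly random members $X,Y$ of $\F$ satisfy $\mathbb E\,\delta_\omega(X,Y)\le1/\tau$.
\end{proposition}

The conclusion yields members $X,Y$ with $\delta_\omega(X,Y)+\delta_\omega(Y,X)\le2/\tau$. Taking a largest avoiding set in each of them, we obtain
\begin{equation}\label{eq:pair}
\text{two mutually avoiding sets with at least $|X|/(2\omega)$ points each.}
\end{equation}
To deduce Theorem~\ref{thm:stab}, let $\tau$ be the least power of two with $\tau\ge\max\{\tau_0,2d\}$, where we may assume that $\tau_0$ is large. Choose $C_0$ so that $d^{C_0}\ge6m\omega$ for all $d\ge2$. By Lemma~\ref{lem:system}(i), the set $P$ contains an $m$-system whose members have at least $|P|/(2m)$ points. They are $\tau$-large, since $d+\log(2m)\le\tau$. Now~\eqref{eq:pair} gives the theorem.

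\subsection{Proof of Proposition~\ref{prop}}

All implied constants below are absolute, and $\tau_0$ is large compared with them. Put
\[
R=\tau^8,\qquad J=\tau^{18},\qquad\tau'=\tau^{22},\qquad m'=(\tau')^{200},\qquad\omega'=(\tau')^{5000}.
\]
We use downward induction on $\tau$. The \emph{base case} is $K\le R$, and there we put $\F'=\F$.

In the \emph{inductive case} $K>R$, we assume the proposition for $\tau'$. Here every $O(\tau^7)$-large set has at least $t2^{K/2}$ points, and~\eqref{eq:long} applies to it. A subset of relative size $\tau^{-O(1)}$ or $2^{-\tau}$ of an $O(\tau)$-large set is again $O(\tau)$-large. Using Lemma~\ref{lem:system}(i), we split each member of $\F$ into $m'/m$ parts of a common size, discarding at most a $\tau^{-2}$ fraction of its points. This gives an $m'$-system $\F'$ of $2\tau$-large sets.

In both cases, choose $X,Y_1,\dots,Y_J\in\F'$ independently and uniformly at random. Let $\hat X,\hat Y_1,\dots,\hat Y_J$ be the members of $\F$ containing them. We call the choice \emph{good} if no line meets all of $\conv\hat X$, $\conv\hat Y_i$, and $\conv\hat Y_j$ for any $i\ne j$, and if, in the inductive case,
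\begin{equation}\label{eq:good}
\sum_{i=1}^J\big(\delta_{\omega'}(X,Y_i)+\delta_{\omega'}(Y_i,X)\big)\le\tau^{-2}.
\end{equation}
By Lemma~\ref{lem:system}(ii), the first condition fails with probability at most $9J^2\tau^{-40}=9\tau^{-4}$. By the induction hypothesis, the sum in~\eqref{eq:good} has expectation at most $2J/\tau'=2\tau^{-4}$. So the choice is good with probability $1-O(\tau^{-2})$.

Fix a good choice. For an index $j$ and a wall $V$ of $Y_j$, consider the states with respect to $(X,V)$. For $i\ne j$, let $\hat W$ be the wall of $\hat Y_i$ between $V$ and $V+\pi$. We say that $p\in X$ is \emph{quiet at $i$} if, for some $j\ne i$, the function $\sigma_p$ has no jump in $\hat W(p)$ and its value there differs from the corner by at most $R$ in each coordinate. The choice of $V$ among the walls of $Y_j$ does not matter.

By~\eqref{eq:state}, two points that are quiet at $i$ with the same $j$ and the same value span no edge in $\hat W$. Hence the points that are quiet at $i$ form a union of at most $\omega_0=J(R+1)^2$ sets avoiding $\hat Y_i$.

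\begin{claim}\label{cl:quiet}
For a good choice, all but at most $2\tau^{-2}|X|$ points of $X$ are quiet at all but at most $\tau^{16}$ indices.
\end{claim}

The claim gives $\sum_i\delta_{\omega_0}(X,\hat Y_i)\le3\tau^{-2}J$ for every good choice. The pairs $(X,\hat Y_i)$ are identically distributed, so $\mathbb E\,\delta_{\omega_0}(X,\hat Y_1)=O(\tau^{-2})$. We now combine the avoiding sets of all parts of $\hat X$. Since $\omega_0m'/m\le\omega$, we get
\[
\mathbb E\,\delta_\omega(\hat X,\hat Y_1)\le\tau^{-2}+\mathbb E\,\delta_{\omega_0}(X,\hat Y_1)\le1/\tau,
\]
which is the proposition. It remains to prove the claim.

\subsection{Proof of Claim~\ref{cl:quiet}}

In the base case, take $j=1$. By Lemma~\ref{lem:join}, both coordinates of the corner are at most $K\le R$. Each $\sigma_p$ has at most $2R$ jumps and the walls are disjoint, so every point is quiet at all but $2R+1$ indices.

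We turn to the inductive case. By~\eqref{eq:good}, there is a set $X^*\subseteq X$ with $|X\setminus X^*|\le\tau^{-2}|X|$ that is, for every $i$, a union of at most $\omega'$ sets avoiding $Y_i$. Thus
\begin{equation}\label{eq:color}
\text{for each $i$, every $O(\tau)$-large subset of $X^*$ has an $O(\tau)$-large subset avoiding $Y_i$.}
\end{equation}
Also by~\eqref{eq:good}, each $Y_i$ has an $O(\tau)$-large subset avoiding $X$. So~\eqref{eq:long} and~\eqref{eq:sum} give
\begin{equation}\label{eq:pin}
S(X,Y_i)\le K+O(\tau)\qquad\text{for every $i$.}
\end{equation}

List the walls of $Y_1,\dots,Y_J$ over $X$ in increasing order as $W_i$, $i\in\mathbb Z$, so that $W_{i+J}=W_i+\pi$. Renumber the sets so that $W_i$ is a wall of $Y_i$, with the indices of the sets read modulo $J$. The \emph{sector} $i$ consists of the edges that lie before $W_{i+1}$ but not before $W_i$. Reversing edges shows that whether a set has an edge in sector $i$ depends only on $i$ modulo $J$.

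\begin{claim}\label{cl:few}
Every $Z_0\subseteq X^*$ with $|Z_0|\ge\tau^{-2}|X|$ has a $\tau^7$-large subset $Z$ that has edges in at most $\tau^7$ sectors modulo $J$.
\end{claim}

We prove this in the next subsection. Suppose that Claim~\ref{cl:quiet} fails. Then we can apply Claim~\ref{cl:few} to the set $Z_0$ of points of $X^*$ that are not quiet at more than $\tau^{16}$ indices. Modulo $J$, the sectors with no edge of $Z$ form at most $\tau^7$ maximal runs.

Let $i,\dots,j$ be one of these runs, and put $V=W_j-\pi$. The set $Z$ avoids $Y_j$. By~\eqref{eq:long} and~\eqref{eq:pin}, every $Z'\subseteq Z$ with $|Z'|\ge2^{-\tau}|Z|$ satisfies $S(Z',Y_j)\ge S(X,Y_j)-R$. So both its outer and its inner chains come within $R$ of the maximum lengths in $X$. A chain in $Z$ between $V$ and $V+\pi$ lies before $W_i$, and one between $V+\pi$ and $V+2\pi$ lies before $W_i+\pi$. Take states with respect to $(X,V)$. By Observation~\ref{obs}, for all but $2^{1-\tau}|Z|$ points $p\in Z$, the state at $\min W_i(p)$ is already within $R$ of the corner in both coordinates.

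For such a point $p$, at most $2R$ jumps of $\sigma_p$ remain. For $i<h<j$, the walls of the sets $\hat Y_h$ containing the walls $W_h$ are pairwise disjoint and lie between $W_i$ and $W_j$. Hence $p$ is quiet at all but $2R+2$ indices of the run.

Since $\tau^72^{1-\tau}<1$, some $p\in Z$ has this property for all runs. This point is quiet at all but $\tau^7(2R+3)\le\tau^{16}$ indices, which contradicts $p\in Z_0$.

\subsection{Proof of Claim~\ref{cl:few}}

\textbf{Step 1: an avoiding pair inside $Z_0$.}
By Lemma~\ref{lem:system}(i), the set $Z_0$ contains an $m'$-system of $O(\tau)$-large sets. The induction hypothesis and~\eqref{eq:pair} give mutually avoiding $O(\tau)$-large sets $Z_1,Z_2\subseteq Z_0$.

Choose a point $z_i\in Y_i$ for each $i$, and let $w_i\subseteq W_i$ be the corresponding walls of the sets $\{z_i\}$. For a given $i$, we can keep at least a third of each of $Z_1$ and $Z_2$ so that $z_i$ lies strictly on the same side of all edges from $Z_2$ to $Z_1$. To do so, compare the medians of the two sets in the angular order around $z_i$. Keep the points strictly before the earlier median in its set, and the points strictly after the later median in the other set.

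We first apply this with $i=0$ and then bisect the range of indices. After $O(\log J)$ rounds, all edges from $Z_2$ to $Z_1$, with suitable angles, lie between two consecutive walls $w_i$. Shifting the indices, we may assume that these are $w_0$ and $w_1$. The sets $Z_1$ and $Z_2$ are still $O(\tau)$-large.

For $2\le i\le J-1$, all these edges have $Y_i$ strictly on the same side. The orientation determinant is affine in each argument, so no line meets all of $\conv Z_1$, $\conv Z_2$, and $\conv Y_i$. Let $V$ be the wall of $Z_2$ over $Z_1$, and $V'$ the wall of $Z_1$ over $Z_2$, that contain the angles of these edges. Both lie between $W_{-1}$ and $W_2$. The outer chains of $Z_1$ with respect to $Z_2$ are those between $V$ and $V+\pi$. The outer chains of $Z_2$ with respect to $Z_1$ are those between $V'+\pi$ and $V'+2\pi$.

\medskip\noindent
\textbf{Step 2: cutting the chains at another wall.}
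Fix $i$ with $2\le i\le J-1$ and put $W=W_i$. The walls
\[
V<W<V+\pi<W+\pi<V+2\pi
\]
bound four consecutive ranges. A chain in $Z_1$ has \emph{type} $1$, $2$, $3$, or $4$ if it lies in the corresponding range. Types of chains in $Z_2$ are defined in the same way, with $V'$ in place of $V$. Let $\alpha_h(Z)$ be the maximum length of a chain of type $h$ in a subset $Z$ of $Z_1$ or of $Z_2$.

A chain of type $2$ in $Z_1$, an edge from $Z_1$ to $Z_2$, and a chain of type $3$ in $Z_2$ together form a chain between $W$ and $W+\pi$. Likewise, a chain of type $4$ in $Z_2$, an edge from $Z_2$ to $Z_1$, and a chain of type $1$ in $Z_1$ (with its angles increased by $2\pi$) form a chain between $W+\pi$ and $W+2\pi$. By~\eqref{eq:pin},
\begin{equation}\label{eq:upper}
\alpha_1(Z_1)+\alpha_2(Z_1)+\alpha_3(Z_2)+\alpha_4(Z_2)\le K+O(\tau).
\end{equation}

Let $Z'\subseteq Z_1$ have at least $2^{-\tau}|Z_1|$ points. By~\eqref{eq:color}, there are $O(\tau)$-large sets $A\subseteq Z'$ and $B\subseteq Z_2$ that avoid $Y_i$. By~\eqref{eq:long}, we have $S(A,Z_2)+S(B,Z_1)\ge2K-O(\tau)$. The inner chains contribute at most $K$ to this sum, by Lemma~\ref{lem:join}, so the outer chains contribute at least $K-O(\tau)$. As $A$ and $B$ have no edges in the walls of $Y_i$, we obtain
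\[
\alpha_1(Z')+\alpha_2(Z')+\alpha_3(Z_2)+\alpha_4(Z_2)\ge K-O(\tau).
\]
Comparison with~\eqref{eq:upper} gives $\alpha_h(Z')\ge\alpha_h(Z_1)-O(\tau)$ for $h=1,2$.

By Observation~\ref{obs}, all but $2^{1-\tau}|Z_1|$ points of $Z_1$ both begin a chain of type $1$ and length at least $\alpha_1(Z_1)-O(\tau)$ and end a chain of type $2$ and length at least $\alpha_2(Z_1)-O(\tau)$. Delete the exceptional points for all $i$, and call the remaining set $Z_3$. It has at least $|Z_1|/2$ points. Any chain of type $3$ in $Z_3$ can be preceded by one of these chains of type $2$, and any chain of type $4$ in $Z_3$ can be followed by one of these chains of type $1$. Using~\eqref{eq:pin} again, we get, for every $i$,
\begin{equation}\label{eq:four}
\alpha_1(Z_3)+\alpha_2(Z_3)+\alpha_3(Z_3)+\alpha_4(Z_3)\le K+O(\tau).
\end{equation}

\medskip\noindent
\textbf{Step 3: the paths pass near prescribed points.}
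From now on, states are taken with respect to $(Z_3,V)$. The lattice paths have $n=S(Z_3,Z_2)$ steps, and $n=K\pm O(\tau)$ by~\eqref{eq:sum} and~\eqref{eq:long}. For $2\le i\le J-1$, put
\[
F_i=\big(c_{Z_3}(V,W_i),\ c_{Z_3}(V+\pi,W_i+\pi)\big)\qquad\text{and}\qquad\sigma_p[i]=\sigma_p(\min W_i(p)).
\]
The coordinates of $F_i$ are $\alpha_1(Z_3)$ and $\alpha_3(Z_3)$. The coordinates of $\sigma_p[i]$ are the maximum lengths of chains of types $1$ and $3$ in $Z_3$ that end at $p$.

Every $Z'\subseteq Z_3$ with at least $2^{-\tau}|Z_3|$ points has an $O(\tau)$-large subset that avoids both $Y_i$ and $Z_2$. So $\sum_h\alpha_h(Z')\ge K-O(\tau)$ by~\eqref{eq:long}. Together with~\eqref{eq:four}, this gives $\alpha_h(Z')\ge\alpha_h(Z_3)-O(\tau)$ for all $h$. By Observation~\ref{obs}, there is a set $Z_4\subseteq Z_3$ with $|Z_4|\ge|Z_3|/2$ such that
\begin{equation}\label{eq:near}
\|\sigma_p[i]-F_i\|_\infty=O(\tau)\qquad\text{for all $p\in Z_4$ and $2\le i\le J-1$.}
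\end{equation}

\medskip\noindent
\textbf{Step 4: there are few prescribed points.}
Let $n_i$ be the sum of the coordinates of $F_i$. Suppose that some $\tau$ of the numbers $n_i$ cut $[0,n]$ into $\tau+1$ intervals, each of length at least $\tau^3$. By~\eqref{eq:near}, a path that fits a point of $Z_4$ has only $O(\tau)$ possible positions after $n_i$ steps. There are at most $\beta(g)$ ways to join two given positions by $g$ steps, and the longest interval has length at least $n/(\tau+1)$. Lemma~\ref{lem:count} therefore gives
\[
|Z_4|\le2t\cdot O(\tau)^\tau\cdot2^n\,\tau^{-3\tau/2}\sqrt{\frac{\tau+1}{n}}\le t\,\tau^{-\tau/2}\,2^{O(\tau)}\beta(K).
\]
For large $\tau$, this is impossible, because $Z_4$ is $O(\tau)$-large.

Hence all $n_i$ lie within $\tau^3$ of a set of at most $\tau+1$ numbers, and they take only $O(\tau^4)$ values. The points $F_i$ are nondecreasing in both coordinates, so there are only $O(\tau^4)$ distinct ones. By~\eqref{eq:near}, all states $\sigma_p[i]$ with $p\in Z_4$ belong to a fixed set $\Sigma$ of $O(\tau^6)$ lattice points.

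The sequence $(\sigma_p[i])_{i=2}^{J-1}$ is nondecreasing, so it is determined by the number of times each element of $\Sigma$ occurs in it. There are at most $J^{|\Sigma|}=2^{O(\tau^6\log\tau)}$ such sequences. Thus a $\tau^7$-large set $Z\subseteq Z_4$ consists of points with the same sequence.

If $Z$ has an edge $(p,q,\theta)$ in a sector $i$ with $2\le i\le J-2$, then~\eqref{eq:state} shows that the first coordinate of $\sigma_q[i+1]$ exceeds that of $\sigma_p[i]$. So the common sequence changes between $i$ and $i+1$, which happens for fewer than $|\Sigma|$ indices. Adding the three remaining sectors, we see that $Z$ has edges in at most $|\Sigma|+3\le\tau^7$ sectors modulo $J$. This proves Claim~\ref{cl:few} and completes the proofs of Proposition~\ref{prop} and of both theorems.

\end{document}
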